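\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\title[On Hodge isometries]{On Hodge isometries of projective irreducible symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{{\sc Theorem}}[section]
\newtheorem{defn}[thm]{{\sc Definition}}
\newtheorem{claim}[thm]{{\sc Claim}}
\newtheorem{prob}[thm]{{\sc Problem}}
\theoremstyle{definition}
\newtheorem{remark}[thm]{{\sc Remark}}
\newtheorem{say}[thm]{}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\Kb}{\overline{K}}
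\newcommand{\lt}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Def}{Def}

\begin{document}

\begin{abstract}
Let $X$ and $X'$ be deformation equivalent projective irreducible symplectic manifolds with second Betti number at least five. We prove that every rational Hodge isometry between their second cohomology groups is induced by an algebraic cycle and extends to an isomorphism of homological motives. There is no further assumption on the deformation type, and none on the Picard number.
\end{abstract}

\maketitle

\section{Introduction}
We first fix two notions.

\begin{defn}
A simply connected compact K\"ahler manifold $X$ is an irreducible symplectic manifold if $H^0(X,\Omega^2_X)$ is spanned by a symplectic form $\sigma$. We write $\dim X=d=2n$ and denote the Beauville--Bogomolov--Fujiki form by $q$.
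\end{defn}

\begin{defn}
A Hodge isometry is an isomorphism of Hodge structures $H^2(X,\Q)\to H^2(X',\Q)$ which preserves $q$. A map between cohomology groups of projective manifolds $X$ and $X'$ is algebraic if it is induced by an algebraic cycle on $X\times X'$ with rational coefficients.
\end{defn}

Let $L$ be a non-zero nef divisor with $q(L)=0$. On a $K3$ surface it gives an elliptic fibration. In higher dimensions, Matsushita \cite{Mat} proved that $L$ gives a Lagrangian fibration when $X$ is projective and the nef dimension of $L$ is less than $d$. Engel and Mauri \cite[Theorem 1.2]{EM} and OpenAI \cite{OAI} have now removed these hypotheses. Thus every deformation class with $b_2\ge5$ contains Lagrangian fibrations. One would like to use them to understand all members of the class, although a very general projective member has no fibration. A basic test is the following case of the Hodge conjecture, which goes back to Shafarevich for $K3$ surfaces.

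\begin{prob}
Is every Hodge isometry between deformation equivalent projective irreducible symplectic manifolds algebraic?
\end{prob}

We answer this for every deformation class with $b_2\ge 5$.

\begin{thm}\label{main}
Let $X$ and $X'$ be deformation equivalent projective irreducible symplectic manifolds with $b_2\ge5$. Every Hodge isometry $H^2(X,\Q)\to H^2(X',\Q)$ extends to an algebraic isomorphism of graded vector spaces $H^*(X,\Q)\to H^*(X',\Q)$ whose inverse is algebraic.
\end{thm}

The cycles come from vector bundles. Let $\fM$ be a connected component of the moduli space of irreducible symplectic manifolds marked by a lattice $\Lambda$. For a twisted vector bundle $\cE$ of rank $r$, let $\kappa(\cE)$ be the $r$-th root of $\ch(\cE^{\otimes r}\otimes\det\cE^{-1})$ with constant term $r$. We identify $\sum x_i\otimes y_i\in\Lambda_\Q\otimes\Lambda_\Q$ with the endomorphism $x\mapsto\sum q(x_i,x)y_i$.

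\begin{thm}\label{kernel}
Assume $\rk\Lambda\ge5$ and $n\ge2$. There is a hyperbolic plane $\Pi\subset\Lambda_\Q$ with the following property. Let $\rho$ be the reflection in any non-isotropic vector of $\Pi$. Then there exist projective $X_1,X_2\in\fM$ and a twisted vector bundle $\cE$ on $X_1\times X_2$ such that:
\begin{enumerate}
\item $\cE$ is the kernel of an equivalence of twisted derived categories.
\item $\mathbb{P}(\cE)$ is the projectivization of a topological vector bundle.
\item The component of $\kappa(\cE)$ in $H^2\otimes H^2$ is a non-zero multiple of $\rho$.
\end{enumerate}
\end{thm}

\begin{remark}
By Witt's theorem, Theorem \ref{main} applies to Hodge isometries of rational transcendental lattices. A CM field is spanned by its elements of absolute value one. Hence all Hodge classes in $H^2(X)\otimes H^2(X)$ are algebraic if the endomorphism field of the transcendental lattice is a CM field. The cases $b_2=3,4$, for which no example is known, are not treated here.
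\end{remark}

\begin{remark}
For $K3$ surfaces Theorem \ref{main} is due to Buskin \cite{Bu} and Huybrechts \cite{Hu2}, after work of Mukai and Nikulin on large Picard numbers. We therefore assume $n\ge2$. For $K3^{[n]}$-type it is due to Markman \cite{Ma2}. We follow their strategy of deforming a Fourier--Mukai kernel and factoring isometries. Locally free kernels were recently constructed for O'Grady's tenfolds by Hartlieb and Shah \cite{HS}, using two transverse Lagrangian fibrations, and for generalized Kummer type by Donovan, Wang and Zhang \cite{DWZ}. These constructions start from the geometry of the known examples. As in \cite{Ma2,HS}, the kernel also yields the Lefschetz standard conjecture, which we use in \ref{end}. For $K3^{[n]}$-type that conjecture was first proved in \cite{CM}.
\end{remark}

\begin{remark}
The difficulty in general is that we do not know the singular fibres over subsets of codimension two. We avoid them by quantizing $X$. A moduli space of sheaves on the fibres then deforms to a variety without a fibration. The models for this are Simpson's passage from Higgs bundles to connections and the Fourier transform of Laumon and Rothstein. The fibration leaves behind a nef class, and Claim \ref{key} determines the curves on which this class is trivial. This takes the place of an analysis of the singular fibres.
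\end{remark}

\section{Proof of Theorem \ref{kernel}}

\begin{say}\label{special}
We choose a member of $\fM$ with two fibrations; compare \cite{KV}. By \cite{AV}, there is a constant $C$ such that, on every member, the walls of the K\"ahler cone inside the positive cone are orthogonal to integral $(1,1)$-classes with $-C\le q<0$. Let $e\in\Lambda$ be primitive and isotropic, and let $p>C$ be an odd prime not dividing the discriminant. Since $\rk\Lambda\ge5$, the space $\Lambda/p\Lambda$ contains a totally isotropic plane through $e$. Lift it to $\Z e+\Z v$ with $q(e,v)\ne0$, and put $\Pi=\Q e+\Q v$ and $T=\Pi^\perp$. Then $p$ divides all values of $q$ on $\Pi\cap\Lambda$.

Let $X\in\fM$ have a very general period in $T$. Then $\NS(X)_\Q=\Pi$, the Hodge endomorphisms of $T$ are scalars, and the ample cone is the positive cone of $\Pi$. In particular, big divisors are ample. By \cite{EM}, the two boundary rays are spanned by the pull-backs $L_i$ of ample divisors under Lagrangian fibrations
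$$f_i:X\to B_i\qquad(i=1,2).$$
The map $(f_1,f_2)$ is finite, so each $f_i$ is equidimensional. By the Fujiki relation and the Hodge index theorem, the restriction of $H^2(X)$ to a smooth fibre of $f_i$ has kernel $L_i^\perp$.
\end{say}

\begin{say}\label{sheaves}
We write $f,B,L,M$ for $f_1,B_1,L_1,L_2$. Everything we prove for $f$ applies also to $f_2$. The generic fibre of $f$ is a torsor under an abelian variety $A$, and $M$ gives an isogeny $\phi_M:A\to\hat A$. Choose an integer $c_0>0$ and a symmetric line bundle $N_0$ on $\hat A$ with $\phi_{N_0}=c_0\phi_M^{-1}$. We use the same $c_0$ for both fibrations.

Let $c$ be a non-zero multiple of $c_0$, of either sign. Let $V$ be the Fourier transform of $N_0^{-c/c_0}$, shifted to be a vector bundle on $A$. Spread it out over a small open set $B^\circ\subset B$, and put $X^\circ=f^{-1}(B^\circ)$. For $x\in X^\circ$, let $P_x$ be the bundle $z\mapsto V(z-x)$ on the fibre through $x$. By \cite{Mu1,Mu2} it is simple and semihomogeneous, hence Gieseker stable and projectively flat, and
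$$c_1(P_x)/\rk P_x=M/c,\qquad \chi(P_x\otimes M^m)=|c|^n(m+1/c)^n .$$
The Fourier transform turns translations into twists by $\mathrm{Pic}^0$, and the normal bundle of a fibre is trivial. Hence $\dim\Ext^1_X(P_x,P_x)\le d$, and $\Ext_X^*(P_x,P_{x'})=0$ for $x\ne x'$.

Thus $X^\circ$ is an open subscheme of a connected component $\cM$ of the moduli space of $(L+M)$-semistable sheaves on $X$. Since $\chi(P_x)=\pm1$, these sheaves are all stable and there is a universal family $\cP$. For numerical reasons each is supported in a fibre of $f$. The resulting map $s:\cM\to B$ has closed graph. It therefore becomes a morphism after a finite universal homeomorphism, which we ignore in numerical and topological arguments. Let $\ell$ be the pull-back by $s$ of the ample class which defines $L$. Note that $\ell^{n+1}=0$.
\end{say}

\begin{claim}\label{codim1}
{\rm(1)} $s^{-1}(B^\circ)=X^\circ$.

{\rm(2)} There is a smooth open subscheme $U\subset\cM$ containing $X^\circ$ such that $X^\circ\subset X$ extends to an open immersion $U\to X$ whose complement has codimension at least two.
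\end{claim}

\begin{proof}
(1) Let $P\in\cM$ be supported on a fibre $F$ over $B^\circ$. As $P$ is simple, it is an $\cO_F$-module. The sheaf $[c]^*P\otimes M^{-c}$ is torsion free and slope semistable, and has the reduced Hilbert polynomial of $\cO_F$. Such a sheaf is an extension of stable bundles with vanishing Chern classes \cite[Theorem 4.1]{La}, so it is homogeneous. Thus $P$ is a simple semihomogeneous bundle of slope $M/c$. By \cite[\S6]{Mu1} it is a twist of some $P_x$ by $\mathrm{Pic}^0(F)$, and hence a translate of $P_x$.

(2) We adapt an argument of Arinkin \cite{Ar}. Let $Y$ be the closure of $X^\circ$ in $\cM\times B$. We work over a smooth open set $B^1\supset B^\circ$ with complement of codimension at least two, which we shrink as needed. We may assume that the fibres $Y_b$ have dimension $n$. Over a point of codimension one, the closure of $A$ in the relative automorphism scheme is flat, hence smooth. So $A$ extends to a smooth commutative group scheme $G$ over $B^1$, with connected fibres, acting on $X$.

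By generic smoothness, we may assume that near each $b\in B^1$ there are $n-1$ functions whose Hamiltonian vector fields are independent at every point of $X_b$. These fields lie in the Lie algebra of $G$. Hence a closed orbit of $G_b$ is an abelian variety of dimension at least $n-1$. It follows that the alternating form $E$ induced by $c_1(M)$ on $\pi_1(G_b)$ has rank at least $2n-2$.

The group $G$ acts on $Y$. The two families $(cg)^*P_y$ and $P_y\otimes g^*M\otimes M^{-1}$ on $G\times_BY$ define the same map to $\cM$, since they do so over $B^\circ$. Thus they differ by a line bundle $\mathcal{L}$ on $G\times_BY$. The slant product with $c_1(\mathcal{L})$ gives a map $m:\pi_1(G_b)\to H^1(Y_b,\Q)$. The value of $m(\gamma)$ on an orbit of a loop $\gamma'$ is $\pm E(\gamma,\gamma')$. Indeed, by continuity this can be checked on a smooth fibre, where it follows from the formula for $c_1(P_x)$.

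Fix $y\in Y_b$. Let $Z$ be a resolution of a component of the support of the complex $\RHom_X(P_y,\cP)$ on $Y_b$. This complex is invariant under tensoring by $\mathcal{L}_g$ for all $g\in G_b$. Pull a suitable cohomology sheaf back to $Z$ and take its determinant modulo torsion. We find that a fixed power of $\mathcal{L}_g|_Z$ is trivial for all $g$. Therefore $m(\gamma)|_Z=0$. Choose $\gamma_1,\dots,\gamma_{2n-2}$ on whose span $E$ is non-degenerate, and an ample class $H$ on $Y_b$. The class $H^{\dim Z}\prod m(\gamma_i)$ has non-zero pull-back under the action map $(S^1)^{2n-2}\times Z\to Y_b$. Since $\dim Y_b=n$, we obtain $\dim Z\le1$.

Let $Y^1\subset\cM$ be the reduced image of the part of $Y$ over $B^1$. We have shown that the pairs in $Y^1\times Y^1$ with $\Ext^*_X(P_y,P_{y'})\neq0$ form a set of dimension $d$. Under this condition, the intersection theorem argument of \cite[Theorem 6.1]{BM} and \cite[\S\S6--7]{BKR}, which is local over $B^1$, shows that $Y^1$ is smooth and that $\cP$ defines a fully faithful functor. So $\Ext^*(P_y,P_y)=\bigwedge^*T_yY^1$. Hence $Y^1$ is open in $\cM$, and its canonical bundle is trivial by Serre duality. The birational relative minimal models $Y^1$ and $f^{-1}(B^1)$ are isomorphic in codimension one. This gives $U$.
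\end{proof}

For a sheaf $\mathcal{G}$ on $X$, let $\nu(\mathcal{G})\in N^1(\cM)_\Q$ be the first Chern class of $R\Gamma(X,\cP\lt\mathcal{G})$ divided by its rank, when the rank is non-zero. We have $\nu(\mathcal{G}\otimes L)=\nu(\mathcal{G})+\ell$. Let $F_2$ be a general fibre of $f_2$.

\begin{claim}\label{ample}
For $k\gg0$, the class $\nu(\cO_{F_2})-\nu(M^k)+(k-1)\ell$ is ample.
\end{claim}

\begin{proof}
Put $a=3\chi(P_x\lt\cO_{F_2})$. We first show that $\nu(\cO_{F_2})-\nu(M^k)+a\ell$ is nef for all large $k$. Pull $\cP$ back to a smooth projective curve $C$. Let $V_1\subset\dots\subset V_j$ be the Harder--Narasimhan filtration of the bundle $R\Gamma(X,\cP\otimes M^k)$ on $C$, with slopes $\mu_1>\dots>\mu_j$. Let $\cP_i\subset\cP\otimes M^k$ be the subsheaf generated by $V_i$. Restriction to a general $F_2$ is exact on this filtration. Let $W_i$ be the direct image on $C$ of $(\cP_i\otimes L^a)|_{F_2\times C}$.

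On $F_2$ the bundle $M$ is trivial and $L^3$ is very ample. By the choice of $a$, the sheaf $W_i/W_{i-1}$ is generically generated by copies of $V_i/V_{i-1}$. So its degree is at least $\mu_i$ times its rank. The ratio $\rk W_i/\rk W_j$ is the ratio of the multiplicities of $\cP_i$ and $\cP$. For large $k$, independently of $C$, it is at least $\rk V_i/\rk V_j$ by \cite[Theorem 4.4.1]{HL}. Summation by parts gives $\mu(W_j)\ge\mu(V_j)$, which is the required nefness.

For $l\gg k\gg0$, the class $\nu(M^l)-\nu(M^k)$ is $s$-ample by Simpson's construction of $\cM$. Apply the nefness with $l$ in place of $k$. We see that the nef class $\nu(\cO_{F_2})-\nu(M^k)+a\ell$ is $s$-ample. Adding any positive multiple of $\ell$ makes it ample.
\end{proof}

\begin{say}\label{quantization}
Choose $c=c_1$ for $f_1$ and $c=c_2$ for $f_2$, and take $k$ large for both. From now on the sheaves on the fibres of $f_1$ are twisted by $L_2^k$, and those on the fibres of $f_2$ by $L_1^k$. Put $R=\C[[\hbar]]$, and let $\Kb$ be an algebraic closure of its fraction field $K$.

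A quantization of $(X,\sigma)$ is a flat, $\hbar$-adically complete sheaf $\cA$ of $R$-algebras which deforms $\cO_X$ along the Poisson bracket. It has a period in $H^2(X,\C)[[\hbar]]$ with constant term $\sigma$. We use two theorems.
\begin{enumerate}
\item The higher terms of the period can be prescribed arbitrarily modulo $H^{0,2}(X)$ \cite[Theorem 1.8]{BK}.
\item A projectively flat bundle $P$ on a smooth projective Lagrangian $F$ deforms to a left $\cA$-module, flat over $R$, if the period restricts on $F$ to $\epsilon\hbar\,(c_1(P)/\rk P-K_F/2)$ \cite[Theorem 1.1]{BC}. Here $\epsilon=\pm1$ is fixed by conventions.
\end{enumerate}
We choose $\cA$ with period
$$\sigma+\epsilon\hbar\bigl((k+1/c_1)L_2-(k+1/c_2)L_1\bigr)\mod H^{0,2}(X)[[\hbar]].$$
Our bundles on the general fibres of $f_1$ deform to left modules, and so do the duals of our bundles on the general fibres of $f_2$. Applying $\mathcal{E}xt^n(-,\cA)$, we see that the bundles on the fibres of $f_2$ deform to right modules. Fix one such right module $Q$.

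Consider flat families of left $\cA$-modules, over schemes on which $\hbar$ is nilpotent, whose closed fibres belong to $\cM$. Artin's criterion, in the form \cite[Theorem A]{Ha}, applies as it does for coherent sheaves. Indeed, automorphisms, deformations and obstructions of a family $P$ are computed by the perfect complex $\RHom_\cA(P,P)$, and effectivity follows from Grothendieck's existence theorem by d\'evissage in $\hbar$. Dividing by scalar automorphisms, we obtain a formal scheme over $R$ with special fibre $\cM$. It carries a twisted universal family, again denoted by $\cP$.

Let $r$ and $r_0$ be the ranks of $R\Gamma(Q\lt_\cA\cP)$ and $R\Gamma(\cP)$. The line bundle
$$\lambda=\det R\Gamma(Q\lt_\cA\cP)^{r_0}\otimes\det R\Gamma(\cP)^{-r}$$
is untwisted. Its class on $\cM$ is a positive multiple of the class $\nu(\cO_{F_2})-\nu(M^k)+(k+1/c_2)\ell$, formed before twisting, which is ample by Claim \ref{ample}. So the formal scheme is the completion of a projective $R$-scheme $\cM_R$. The twist algebraizes as the class of the Azumaya algebra $\End R\Gamma(\cP)$. We replace $\lambda$ by a very ample power.

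The scheme $\cM_R$ is smooth over $R$ along $U$. Indeed, its completion embeds locally in a smooth formal scheme with special fibre $U$. A section passes through every point of $X^\circ$, so the leading $\hbar$-coefficient of any equation vanishes. Let $\cY$ be the irreducible component of $\cM_R$ containing $U$. Its generic fibre has a smooth rational point, so it is geometrically integral.
\end{say}

\begin{claim}\label{model}
There are a smooth projective $R$-scheme $\cX$ with special fibre $X$, an open subscheme $\cU\subset\cY$ with special fibre $U$, and an open immersion $\cU\to\cX$ extending $U\to X$.
\end{claim}

\begin{proof}
The bundle $\lambda|_U$ extends to a big, hence ample, bundle $\lambda_X$ on $X$. Let $S$ be a resolution of the closure of $U$ in $\cM$. Every exceptional divisor over $X$ has positive discrepancy. So we can fix $m$ such that
$$H^0(S,j(mK_S+\lambda))=H^0(X,j\lambda_X)\qquad(j\ge0).$$
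Let $Y_K$ be a resolution of the generic fibre of $\cY$. We claim that
\begin{equation}\label{lower}
h^0(Y_K,j(mK_{Y_K}+\lambda))\ge h^0(X,j\lambda_X).
\end{equation}
Consider the closure of the image of $\operatorname{Spec}R$ in the Hilbert scheme, and a curve in it through the special point and a very general point. It suffices to prove (\ref{lower}) for the general fibre over the normalization of this curve. Resolve the total space, without changing it along $U$, so that the closure $S$ of $U$ is a smooth divisor.

Since $S$ is not uniruled, neither is the general fibre, whose canonical class is therefore pseudo-effective. Let $D$ be the sum of $\lambda/m$ and many general fibres. Then $D$ is nef and big, $S\not\subset\mathbf{B}_+(D)$, and the sum of the canonical class and $S+D$ is big. Under these conditions all sections of $jm(K_S+D)$ extend to the total space \cite[Theorem A]{EP}. This proves (\ref{lower}).

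Let $\mathcal{R}_j$ be the $R$-lattice of sections of $j(mK_{Y_K}+\lambda)$ which are regular along $U$. Since $K_U$ is trivial, $\mathcal{R}_j/\hbar\mathcal{R}_j$ embeds in $H^0(U,j\lambda)=H^0(X,j\lambda_X)$. By (\ref{lower}) this is an isomorphism. Hence $\bigoplus\mathcal{R}_j$ is finitely generated, and $\cX=\operatorname{Proj}\bigoplus\mathcal{R}_j$ is flat with special fibre $X$. The birational map $\cY\dashrightarrow\cX$ is defined and \'etale along $U$, so it is an open immersion near $U$.
\end{proof}

\begin{claim}\label{picard}
The variety $\bar X=\cX_{\Kb}$ has Picard number one.
\end{claim}

\begin{proof}
Otherwise $L$ stays of type $(1,1)$ in $\cX$, and the Kodaira--Spencer class in $H^1(T_X)\cong H^{1,1}(X)$ is orthogonal to $L$. Its restriction to a fibre $F\subset X^\circ$ vanishes by \ref{special}. This restriction is the obstruction to deforming $F$ \cite{Vo}. So $F\subset U$ lifts to a subscheme of $\cU$ flat over $R/\hbar^2$, and $\cP$ gives a flat deformation modulo $\hbar^2$ of the bundle $V(z-x)\otimes M^k$ on $F\times F$, up to a twist in $x$.

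Let $a$ be a local section of $\cA$ whose reduction vanishes on $F\subset X$. It acts on this deformation as $\hbar\nabla_a$. Here $\nabla_a$ is linear over functions of $x$, and is a first order operator in $z$ whose symbol is the Hamiltonian field of $a$. The same holds for a single member $P_{x_0}$. On $\mathcal{H}om(P_{x_0},\cP)$ the induced operator depends only on the class of $a$ in $N_F^*\cong T_F$, and does so linearly. Thus this bundle has a holomorphic connection in the $z$-direction. But its first Chern class has a non-zero component in $H^0(\Omega^1_F)\otimes H^1(\cO_F)$, a contradiction.
\end{proof}

Let $Y$ be a smooth projective variety over $\Kb$ with birational morphisms to $\cY_{\Kb}$ and to $\bar X$, both isomorphic over $\cU_{\Kb}$. We denote the second by $\pi:Y\to\bar X$. A closed point $y\in Y$ specializes to a point of $\cM$, whose image under $s$ we denote by $b(y)\in B$.

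\begin{claim}\label{key}
An irreducible curve $C\subset Y$ is contracted by $\pi$ if and only if $b$ takes finitely many values on $C$. In that case $b$ is constant on $C$.
\end{claim}

\begin{proof}
We use \'etale cohomology with coefficients in $\Q_p$. The class $\ell\in H^2(\cM)=H^2(\cM_R)$ gives $\ell_Y\in H^2(Y)$ with $\ell_Y^{n+1}=0$. The number $\ell_Y\cdot C$ is the degree of $\ell$ on the specialization of $C$, which is connected. It is a non-negative integer, and it vanishes exactly when $b$ is constant on $C$, or equivalently takes finitely many values.

We have $\pi_*\ell_Y=L$ in $H^2(\bar X)=H^2(X)$. Indeed, both classes have the image $L|_U$ under the nearby cycle map $H^2(\cU_{\Kb})\to H^2(U)$, and $H^2(X)\to H^2(U)$ is injective. Decompose them into algebraic and transcendental parts:
$$\ell_Y=D+t,\qquad L=H+t .$$
Then $D$ is a nef $\Q$-divisor and $H=\pi_*D$. By Claim \ref{picard} and $q(L,\lambda_X)>0$, the class $H$ is ample. By the negativity lemma, $\pi^*H-D$ is effective. It suffices to prove $D^d=H^d$. Indeed, subtracting a non-zero effective divisor from a nef and big one lowers its volume \cite[Theorem A]{FKL}, so we then have $D=\pi^*H$.

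Identify $\Kb$ with $\C$ and embed $\Q_p$ in $\C$. Let $T'$ be the complexified transcendental lattice of $\bar X$, which is also that of $Y$. On $\C\oplus T'$ consider the polynomial
$$\delta(u,w)=\int_Y(uD+w)^d-\int_{\bar X}(uH+w)^d .$$
It vanishes for $u=0$ and is invariant under the Hodge group. It vanishes to order at least $n$ at $(1,t)$, because $\ell_Y^{n+1}=L^{n+1}=0$.

By \cite{Za}, $T'$ is an orthogonal sum $\bigoplus T_i$ and the Hodge group is a product of groups $SO(T_i)$, or of groups $GL(W_i)$ with $T_i=W_i\oplus W_i^*$. So the invariants are generated by the forms $q_i=q|_{T_i}$. Restrict $\delta$ to those $T_i$ in which $t$ has a non-zero component. Then $\delta$ is a form of degree $n$ in the variables $(u^2,q_i)$, and the map $(u,w)\mapsto(u^2,q_i)$ is submersive at $(1,t)$. A form of degree $n$ with a zero of order $n$ is invariant under translation in the direction of that zero. This direction is transverse to the hyperplane $u^2=0$, on which the form vanishes. Hence the form is zero, and $D^d=H^d$.
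\end{proof}

\begin{say}\label{category}
Let $\cD$ be the direct limit of the categories $D^b_{\rm coh}(\cA\otimes_RR')[\hbar^{-1}]$ over $R'=\C[[\hbar^{1/m}]]$. It is a $\Kb$-linear triangulated category with a standard t-structure. We use the following facts from \cite[Proposition 2.3.18, Theorems 3.2.1 and 3.3.3]{KS}. A non-zero object has coisotropic support. The spaces $\Hom$ are finite dimensional. There is a Serre functor, given by a bimodule which deforms $\omega_X[d]$. This functor is $[d]$, since $H^1(\cO_X)=H^0(T_X)=0$.

Let $\cH$ be the category of objects of the heart supported in finitely many fibres of $f_1$. Let $\cD_\cH\subset\cD$ consist of the objects with cohomology in $\cH$. Write $S^\vee=R\mathcal{H}om(S,\cA)$, put $N=Q^\vee$, and define
$$\Xi(S)=\RHom(N,S)=R\Gamma(Q\lt_\cA S).$$
For $S\in\cH$ this lies in degrees $\le0$, because the two supports meet in a finite set. The sheaf $\mathcal{E}xt^i(S,\cA)$ has support of codimension at least $i$, so it vanishes in $\cD$ for $i>n$. Hence the dual $R\Gamma(S^\vee\lt Q^\vee)[d]$ of $\Xi(S)$ also lies in degrees $\le0$. Thus $\Xi(S)$ lies in degree zero. Its dimension is the intersection number of the support cycles, which is positive if $S\ne0$. So $\Xi$ is exact and faithful on $\cH$, and objects of $\cH$ have finite length. The same vanishing holds for any right module supported in a fibre of $f_2$ in place of $Q$.

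Sheaves on $Y$ will be twisted by the inverse of the twist of $\cP$. Extending them to a projective model of $Y$ over $\cM_R$, tensoring with $\cP$ and pushing forward defines a functor $\Phi:D^b(Y)\to\cD$. The object $P_y=\Phi(\cO_y)$ lies in $\cH$, is supported over $b(y)$, and has $\dim\Xi(P_y)=r$. By the projection formula and Serre duality, $\Phi$ has the adjoints
$$\Phi^L(S)=\RHom(S,\cP)^*,\qquad\Phi^R=\Phi^L\otimes\omega_Y .$$
In particular $W=\Phi^L(N)$ is a vector bundle of rank $r$. By Claim \ref{key}, $\Phi$ sends complexes supported on a fibre of $\pi$ into $\cD_\cH$, and $\Phi^L$ sends $\cD_\cH$ to complexes supported on finitely many fibres of $\pi$.
\end{say}

\begin{claim}\label{split}
The object $N$ is the image of an idempotent $\varepsilon\in\End(\Phi W)$. Locally over $\bar X$, the morphism $W\to\Phi^R\Phi W$ adjoint to $\varepsilon-1$ is killed by a non-zero function.
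\end{claim}

\begin{proof}
The Jacobian of $\pi$ is a section of $\omega_Y$, and gives a map $j:\Phi^L\to\Phi^R$. Let $\theta$ be the composite
$$\mathrm{id}\to\Phi\Phi^L\to\Phi\Phi^R\to\mathrm{id}.$$
Let $y\in Y$ specialize to $x\in X^\circ$. By Claim \ref{codim1}, the restriction of $\RHom(P_y,\cP)$ to the special fibre is $\cO_x[-d]$. Hence $\Phi^LP_y=\cO_y$. The units and counits are therefore isomorphisms on $\cO_y$ and on $P_y$. Since $j$ does not vanish at $y$, we have $\theta_{P_y}\neq0$. The objects $N$ and $P_y$ have only scalar endomorphisms and $\Hom(N,P_y)\ne0$. So $\theta_N$ is the same non-zero scalar, and $N$ is a summand of $\Phi W$.

The projection $\tau:\Phi W\to N$ is adjoint to $j$, up to a scalar. The unit $W\to\Phi^R\Phi W$ is an isomorphism near $y$, as one sees by applying $\RHom(\cO_y,-)$. Hence $\Phi^R(\tau)$ is an isomorphism on a dense open subset of $Y$. The last assertion follows from $\tau(\varepsilon-1)=0$.
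\end{proof}

\begin{claim}\label{simple}
Every $P_y$ is a simple object of $\cH$. Moreover $\Ext^*(P_y,P_y)$ is an exterior algebra on $d$ generators of degree one, and non-isomorphic $P_y$ are orthogonal.
\end{claim}

\begin{proof}
We first construct an injective cogenerator of $\operatorname{Ind}\cH$. For a closed point $x\in\bar X$ with local parameters $z_1,\dots,z_d$, consider the ind-object
$$\mathbf{T}_x=\varinjlim_m\Phi\bigl(W\otimes\mathbf{L}\pi^*(\cO_{\bar X,x}/(z_1^m,\dots,z_d^m))\bigr)$$
of $\cD_\cH$, with the transition maps which compute local cohomology. By adjunction and \ref{category}, $\mathbf{T}=\bigoplus_x\mathbf{T}_x$ represents the functor $S\mapsto\Hom(S,\Phi W[d])$ on $\cD_\cH$. So $\varepsilon$ acts on $\mathbf{T}$. We have
$$\Xi(H^i\mathbf{T}_x)=H^{d+i}_{\pi^{-1}(x)}(Y,\mathcal{E}nd\,W),$$
so $H^i\mathbf{T}=0$ unless $-d\le i\le0$. Put $I_x=H^0\mathbf{T}_x$ and $I=\bigoplus I_x$. Let $O$ be the completed local ring of $x$, which acts on $I_x$, and let $Y_O$ be the base change of $Y$. By duality,
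$$\Xi(I_x)^*=H^0(Y_O,\mathcal{E}nd\,W\otimes\omega_Y).$$
This is a finite torsion free $O$-module of rank $r^2$. So every non-zero element of $O$ acts surjectively on $I_x$. By Claim \ref{split}, $\varepsilon$ is then the identity on $I$.

The image of $\varepsilon$ in the hypercohomology spectral sequence is
$$\Ext^i_\cD(S,\varepsilon H^j\mathbf{T})\Longrightarrow\Hom(S,N[d+i+j])\qquad(S\in\cH).$$
The abutment is $\Xi(S)^*$ for $i+j=0$ and is zero otherwise. If $j$ is minimal with $\varepsilon H^j\mathbf{T}\ne0$, the term with $i=0$ survives and is non-zero for some $S$. So $j=0$. We conclude that
$$\Hom(S,I)=\Xi(S)^*,\qquad\Ext^i_\cD(S,I)=0\quad(i>0).$$
Thus $I$ is an injective cogenerator, and the groups $\Ext^i$ in $\cH$ and in $\cD$ agree.

The $O$-module $\Hom(I_x,I)=\Xi(I_x)^*$ contains $\End(W|_{Y_O})$, which has the same rank. So every morphism $I_x\to I$, composed with a suitable non-zero element of $O$, comes from $\End(W|_{Y_O})$. Since that element is surjective, the morphism is $O$-linear and lands in $I_x$. The twist of $W$ comes from $\bar X$, by birational invariance of the Brauer group, and so is trivial on $Y_O$. Therefore $\Sigma=\End(I_x)$ is a finite torsion free $O$-algebra which is generically the algebra of $r\times r$ matrices. By Gabriel's duality \cite[Chapter IV]{Ga}, $\cH$ is a direct sum of categories $\cH_x$, and $\Hom(-,I_x)$ is an anti-equivalence from $\cH_x$ to the $\Sigma$-modules of finite length.

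We show that $\Sigma\cong M_r(O)$; compare \cite[\S3]{IR}. Modules of finite length satisfy $\Ext^i(S,S')=\Ext^{d-i}(S',S)^*$ functorially. So $\Sigma$ has global dimension $d$. Take $S'=\Sigma/\mathfrak{m}^l\Sigma$ and pass to the limit. We find that $\Ext^i(S,\Sigma)$ is $S^*$ for $i=d$ and zero otherwise. Hence $\Sigma$ is free over $O$, and local duality gives $\Hom_O(\Sigma,O)\cong\Sigma$ as bimodules. At a prime of height one, $\Sigma$ is then a hereditary order whose dual is generated by a central element. Such an order in a matrix algebra is maximal. Thus $\Sigma$ is free and Azumaya in codimension one. It is therefore Azumaya, and $\Sigma\cong M_r(O)$.

So $\cH_x$ has a single simple object. Its $\Ext$ algebra is exterior, and its image under $\Xi$ has dimension $r$. As $\dim\Xi(P_y)=r$, the claim follows.
\end{proof}

\begin{say}\label{equivalence}
Distinct points of $\cY_{\Kb}$ give non-isomorphic objects. Indeed, an isomorphism can be scaled to a map of lattices with non-zero reduction, and this is an isomorphism by stability. The tangent space of $\cM_{\Kb}$ at $y$ is $\Ext^1(P_y,P_y)$. By Claim \ref{simple}, $\cY_{\Kb}$ is smooth and the Kodaira--Spencer map is bijective.

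Define $\Phi$ now on $\cY_{\Kb}$. The complex $\RHom(P_y,\cP)$ is supported at $y$, has amplitude $[0,d]$, and has cyclic top cohomology. By the acyclicity lemma and the injectivity of the Kodaira--Spencer map, it is $\cO_y[-d]$. Since points form a spanning class, $\Phi$ is fully faithful. The identity $\Phi^R=\Phi^L\otimes\omega$ shows that $\cY_{\Kb}$ has trivial canonical bundle. It is thus isomorphic to $\bar X$ in codimension one, and $\cY_{\Kb}\cong\bar X$ by Claim \ref{picard}. As the Serre functor of $\cD$ is a shift, the image of $\Phi$ is a direct factor of $\cD$.

We now have a family $\cP$ of left modules on a variety $\bar X_1$. In the same way, $f_2$ gives a family $\mathcal{Q}$ of right modules on a variety $\bar X_2$. Put
$$\cE=R\Gamma(\mathcal{Q}\lt_\cA\cP).$$
It is a twisted perfect complex on $\cY_1\times_R\cY_2$. By \ref{category}, it is a vector bundle of rank $r$ on $\bar X_1\times\bar X_2$. For $y\in\bar X_2$, the object $Q_y^\vee$ is indecomposable and $\Phi^L(Q_y^\vee)=\cE_y^*\ne0$, so it lies in the image of $\Phi$. Hence
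$$\Ext^*(\cE_y,\cE_{y'})=\Ext^*(Q_y,Q_{y'}).$$
By Claim \ref{simple} for $f_2$ and the twisted Bondal--Orlov criterion \cite[Theorem 3.2.1]{Ca}, $\cE$ is the kernel of an equivalence.

The schemes $\cX_i$, $\cY_i$, $\cU_i$ and the complex $\cE$ are defined over a finitely generated $\C$-subalgebra of some $R'$. We specialize to a general complex point of its spectrum, close to the point $\hbar=0$ in the classical topology. This gives small projective deformations $X_1,X_2\in\fM$ of $X$ and a twisted bundle $\cE$ satisfying (1) of Theorem \ref{kernel}.

We have $H_2(U_i,\Z)=H_2(X,\Z)$, and compact cycles in $U_1\times U_2$ move to nearby fibres. So (2) and (3) can be checked for the restriction $\cE_0$ of $\cE$ to $U_1\times U_2$. As $\cE_0$ is untwisted, (2) holds. The following claim gives (3), since $c_2/c_1$ is an arbitrary non-zero rational number, and so completes the proof.
\end{say}

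\begin{claim}\label{reflection}
There is $t_0\in\Q^*$, independent of $c_1$ and $c_2$, such that the component $\psi$ of $\kappa(\cE)/r$ in $H^2\otimes H^2$ is a non-zero multiple of the reflection in $c_1L_1-t_0c_2L_2$. Moreover, $\mathbb{P}(\cE)$ deforms over the graph of an isomorphism of germs $\Def(X_1)\cong\Def(X_2)$.
\end{claim}

\begin{proof}
Let $p_2$ be the projection to $X_2$. By (1), $R^ip_{2*}\mathcal{E}nd\,\cE=\bigwedge^iT_{X_2}$. For $i=0,2$, the trace summand $R^ip_{2*}\cO=\cO$ accounts for all global sections. The Leray spectral sequence for the traceless part gives
$$H^1(\mathcal{E}nd_0\cE)=0,\qquad H^2(\mathcal{E}nd_0\cE)\cong H^1(T_{X_2}).$$
The last isomorphism is contraction with the Atiyah class, which is the obstruction map. The same holds for $X_1$. The locus in $\Def(X_1)\times\Def(X_2)$ over which $\mathbb{P}(\cE)$ deforms is the zero locus of a map to $H^2(\mathcal{E}nd_0\cE)$ with this differential. By the implicit function theorem it is a graph as asserted. Along it $\psi$ stays a morphism of Hodge structures. So $\psi$ sends an open part of the quadric $q=0$ to periods or to zero, and it is either zero or a similitude.

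The class $\kappa(\cE_0)$ is algebraic, so $\psi$ is also a Hodge endomorphism of $H^2(X,\Q)$. It therefore preserves $\Pi$ and acts on $T$ by a rational scalar $u$. We compute $\psi(L_1)$ and $u$ by Grothendieck--Riemann--Roch.

Restrict first to $F\times U_2$, where $F\subset U_1$ is a general fibre of $f_1$. Let $\xi$ be the mixed K\"unneth component of the pull-back of $c_1(M)$ by the difference map on $F\times F$. The component of $\kappa(\cE_0)/r$ in $H^2(F)\otimes H^2(U_2)$ is a fixed multiple of the direct image of $\xi^2/2c_1^2$, restricted to the support of $\mathcal{Q}$. On a complete curve $C\subset U_2$, its value is a multiple of the integral of $\xi^2$ over the image of $F\times_{B_2}C$ in $F$. This is zero if $C$ lies in a general fibre of $f_2$, and non-zero if $C$ is a general complete intersection. By \ref{special}, this means
$$\psi(L_1)=a\,c_1^{-2}L_2,$$
where $a\ne0$ is independent of $c_1,c_2$. In particular $\psi$ is a similitude and $u\neq0$.

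Restrict next to $X_1^\circ\times X_2^\circ$, where $X_i^\circ=f_i^{-1}(B_i^\circ)$. After shrinking $B_i^\circ$, the bundles $V_i$ of \ref{sheaves} have $\ch V_i=(\rk V_i)\exp(\vartheta_i/c_i)$, with $\vartheta_i$ independent of $c_i$. Up to line bundles from the factors, $\cE_0$ is the direct image of $V_1(z-x_1)\otimes V_2(z-x_2)$ under the finite flat map
$$\beta:X_1^\circ\times_{B_1}X\times_{B_2}X_2^\circ\to X_1^\circ\times X_2^\circ .$$
The space $T$ injects into the quotient of $H^2(X_i^\circ)$ by $H^2(B_i^\circ)$ and the divisor classes, because $T$ is irreducible and $\sigma$ is not pulled back from $B_i^\circ$. The terms of $\ch_2(\cE_0)$ without $\vartheta_2$ are pulled back from $X_1^\circ\times B_2^\circ$, and similarly for $\vartheta_1$. So only $\beta_*(\vartheta_1\vartheta_2)/c_1c_2$ contributes to $T\otimes T$. Thus $u=u_0/c_1c_2$ with $u_0$ independent of $c_1,c_2$.

Put $t_0=a/u_0$. The isometry $\psi/u$ fixes $T$ and sends $c_1L_1$ to $t_0c_2L_2$. It is the asserted reflection.
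\end{proof}

\section{Proof of Theorem \ref{main}}

\begin{say}\label{torelli}
Let $\Omega$ be the period domain of $\Lambda$. We use the following facts \cite{Hu1,Ve,Ma1}. The period map $\fM\to\Omega$ is surjective. The monodromy group $\Gamma$ has finite index in $O(\Lambda)$. A member of $\fM$ is projective if and only if it has a rational $(1,1)$-class of positive square. Two members with the same period are related by a limit of graphs of isomorphisms. This cycle induces a graded isomorphism of cohomology compatible with the markings.

Fix $\rho$ and $\cE$ as constructed above. Let $\varphi:H^*(X_1,\Q)\to H^*(X_2,\Q)$ be the map induced by $\kappa(\cE)\sqrt{\mathrm{td}_{X_1\times X_2}}$. The next claim is a form of a lemma of Markman \cite[\S4]{Ma2}.
\end{say}

\begin{claim}\label{reverse}
For every $i$, $\varphi$ maps $H^{2d-i}(X_1,\Q)$ isomorphically onto $H^i(X_2,\Q)$.
\end{claim}

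\begin{proof}
The assertion is topological, so we may deform as in Claim \ref{reflection}. By (2) of Theorem \ref{kernel}, the twist is given by rational classes $\beta_1,\beta_2\in\Lambda_\Q$, defined modulo $\Lambda$. Choose large representatives such that $\beta_1$ and $\rho\beta_2$ are close in direction to two independent K\"ahler classes of $X_1$. On a small deformation both are of type $(1,1)$. There both manifolds are projective and $\cE$ is untwisted. It is still the kernel of an equivalence, since this is an open condition.

By \cite[Theorem A]{Ta}, the cohomological action of an equivalence conjugates the Looijenga--Lunts--Verbitsky Lie algebras. It differs from $\varphi$ by exponentials of divisor classes, so the same holds for $\varphi$. The class $\varphi([\mathrm{pt}])$ is therefore a highest weight vector for some Borel subalgebra. Its component in degree zero is $r$, so it lies in the irreducible representation generated by $1$ and has the form $r\exp(x)$ with $x\in H^2$. Its component in degree two is zero, so it equals $r$. The same argument applies to $\varphi^{-1}$. Thus $\varphi$ interchanges the stabilizers of the lines $H^0$ and $H^{2d}$. These are the two opposite parabolic subalgebras defined by the grading, so $\varphi$ reverses the grading.
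\end{proof}

\begin{claim}\label{everywhere}
Let $X,X'\in\fM$ be projective, with periods $p$ and $\rho p$. Then there is an algebraic class on $X\times X'$ which induces isomorphisms $H^{2d-i}(X,\Q)\to H^i(X',\Q)$ for all $i$, and whose component in $H^2\otimes H^2$ is a non-zero multiple of $\rho$.
\end{claim}

\begin{proof}
By \ref{torelli}, the assertion depends only on $p$. It is invariant under the finite index subgroup $\Gamma'=\Gamma\cap\rho\Gamma\rho$ of $\Gamma$. By Claims \ref{reflection} and \ref{reverse}, it holds at all projective periods in a non-empty open set $\Omega_0\subset\Omega$.

Let $h$ be an ample class on $X$ and let $\Omega_h$ be the connected component of $\Omega\cap h^\perp$ containing $p$. We show that a $\Gamma'$-translate of $\Omega_h$ meets $\Omega_0$; compare \cite{AnV}. Rational isotropic vectors are dense among the real ones. So there is one, $e$, such that $q(e,h)\ne0$ and $e^\perp$ meets $\Omega_0$. For rational $x\in e^\perp$ let $E(e,x)$ be the Eichler transvection. For $m$ large and divisible, $E(e,mx)$ lies in $\Gamma'$, and the direction of $E(e,mx)h$ tends to that of $-q(x)q(e,h)e$ if $q(x)\ne0$. Since $\rk\Lambda\ge5$, both signs of $q(x)$ occur. In both cases the translate of $h^\perp$ meets $\Omega_0$. The two signs give the two orientations of the positive three-space, and hence translates of the two components of $\Omega\cap h^\perp$.

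So the assertion holds on a non-empty open subset of $\Omega_h$. Components of relative cycle spaces of a family of compact K\"ahler manifolds are proper over the base. Hence, locally on $\Omega_h$, the set where the assertion holds is a countable union of closed analytic subsets. By Baire's theorem and connectedness it is all of $\Omega_h$.
\end{proof}

\begin{claim}\label{generate}
The group $O(\Lambda_\Q)$ is generated by $\Gamma$ and the reflections in the vectors of $\Pi$.
\end{claim}

\begin{proof}
The subgroup which they generate contains $O(\Pi)$. It contains $E(L_i,x)$ for $x$ in a lattice of $T$, and hence, by conjugation with $O(\Pi)$, for all $x\in T$. If $q(x)\ne0$, the transvections $E(L_i,\Q x)$ generate the image of $SL_2(\Q)$ in $SO(\Pi\oplus\Q x)$. Its Weyl element preserves $\Pi$ and sends $x$ to $-x$. So the subgroup contains the reflection in $x$, hence $O(T)$, and hence the whole stabilizer of the line $\Q L_1$. The transvections and $O(\Pi)$ move every isotropic line to $\Q L_1$. This proves the claim.
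\end{proof}

\begin{say}\label{end}
\begin{proof}[Proof of Theorem \ref{main}]
Let $X\in\fM$ be projective with period $p$. Take a reflection $\rho$ as above and $X'\in\fM$ with period $\rho p$. For $i\le d$, Claim \ref{everywhere}, the hard Lefschetz theorem on $X'$ and the transposed correspondence give algebraic isomorphisms
$$H^{2d-i}(X)\to H^i(X')\to H^{2d-i}(X')\to H^i(X).$$
By \cite[Theorem 4-1]{Kl}, the inverses of the Lefschetz isomorphisms of $X$ and its K\"unneth projectors are algebraic.

Compose the correspondence of Claim \ref{everywhere} with the Lefschetz isomorphisms and their inverses. We obtain a graded algebraic isomorphism $H^*(X)\to H^*(X')$. By the Fujiki relation, it is a non-zero multiple of $\rho$ on the transcendental lattice. Every linear map $\NS(X)_\Q\to\NS(X')_\Q$, extended by zero, is algebraic. So we can arrange that the isomorphism equals $\rho$ on $H^2$.

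Now let $g$ be the given Hodge isometry. Mark the two manifolds so that they lie in the same component $\fM$. By Claim \ref{generate}, $g$ is a product of elements of $\Gamma$ and reflections in vectors of $\Pi$. The intermediate periods belong to projective members of $\fM$. Each factor extends to a graded algebraic isomorphism, by \ref{torelli} for the elements of $\Gamma$ and by the preceding paragraph for the reflections. Their composite extends $g$. The same construction applies to $g^{-1}$. The composite of the two extensions is an algebraic automorphism, whose inverse is algebraic by the Cayley--Hamilton theorem. Hence the extension of $g$ has an algebraic inverse.
\end{proof}
\end{say}

\begin{thebibliography}{99}
\bibitem{AV} E.~Amerik and M.~Verbitsky, \emph{Collections of parabolic orbits in homogeneous spaces, homogeneous dynamics and hyperk\"ahler geometry}, Int. Math. Res. Not. (2020).
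\bibitem{AnV} S.~Anan'in and M.~Verbitsky, \emph{Any component of moduli of polarized hyperk\"ahler manifolds is dense in its deformation space}, arXiv:1008.2480.
\bibitem{Ar} D.~Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. \textbf{18} (2011).
\bibitem{BC} V.~Baranovsky and T.~Chen, \emph{Quantization of vector bundles on Lagrangian subvarieties}, Int. Math. Res. Not. (2019).
\bibitem{BK} R.~Bezrukavnikov and D.~Kaledin, \emph{Fedosov quantization in algebraic context}, Mosc. Math. J. \textbf{4} (2004).
\bibitem{BKR} T.~Bridgeland, A.~King and M.~Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. \textbf{14} (2001).
\bibitem{BM} T.~Bridgeland and A.~Maciocia, \emph{Fourier--Mukai transforms for K3 and elliptic fibrations}, J. Algebraic Geom. \textbf{11} (2002).
\bibitem{Bu} N.~Buskin, \emph{Every rational Hodge isometry between two K3 surfaces is algebraic}, J. Reine Angew. Math. \textbf{755} (2019).
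\bibitem{Ca} A.~C\u{a}ld\u{a}raru, \emph{Derived categories of twisted sheaves on Calabi--Yau manifolds}, thesis, Cornell University, 2000.
\bibitem{CM} F.~Charles and E.~Markman, \emph{The standard conjectures for holomorphic symplectic varieties deformation equivalent to Hilbert schemes of K3 surfaces}, Compos. Math. \textbf{149} (2013).
\bibitem{DWZ} W.~Donovan, C.~Wang and N.~Zhang, \emph{D-equivalence conjecture for hyperk\"ahler varieties of generalized Kummer type}, arXiv:2611.04118.
\bibitem{EP} L.~Ein and M.~Popa, \emph{Extension of sections via adjoint ideals}, Math. Ann. \textbf{352} (2012).
\bibitem{EM} P.~Engel and M.~Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.
\bibitem{FKL} M.~Fulger, J.~Koll\'ar and B.~Lehmann, \emph{Volume and Hilbert function of $\mathbb{R}$-divisors}, Michigan Math. J. \textbf{65} (2016).
\bibitem{Ga} P.~Gabriel, \emph{Des cat\'egories ab\'eliennes}, Bull. Soc. Math. France \textbf{90} (1962).
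\bibitem{Ha} J.~Hall, \emph{Openness of versality via coherent functors}, J. Reine Angew. Math. \textbf{722} (2017).
\bibitem{HS} M.~Hartlieb and S.~Shah, \emph{Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations}, arXiv:2608.13403.
\bibitem{Hu1} D.~Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. \textbf{135} (1999); erratum, \textbf{152} (2003).
\bibitem{Hu2} D.~Huybrechts, \emph{Motives of isogenous K3 surfaces}, Comment. Math. Helv. \textbf{94} (2019).
\bibitem{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.
\bibitem{IR} O.~Iyama and I.~Reiten, \emph{Fomin--Zelevinsky mutation and tilting modules over Calabi--Yau algebras}, Amer. J. Math. \textbf{130} (2008).
\bibitem{KV} L.~Kamenova and M.~Verbitsky, \emph{Roundness of the ample cone and existence of double Lagrangian fibrations on hyperk\"ahler manifolds}, arXiv:2109.08088.
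\bibitem{KS} M.~Kashiwara and P.~Schapira, \emph{Deformation quantization modules}, Ast\'erisque \textbf{345} (2012).
\bibitem{Kl} S.~Kleiman, \emph{The standard conjectures}, in Motives, Proc. Sympos. Pure Math. \textbf{55}, Part 1, 1994.
\bibitem{La} A.~Langer, \emph{On the S-fundamental group scheme}, Ann. Inst. Fourier \textbf{61} (2011).
\bibitem{Ma1} E.~Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, in Complex and differential geometry, Springer, 2011.
\bibitem{Ma2} E.~Markman, \emph{Rational Hodge isometries of hyper-K\"ahler varieties of $K3^{[n]}$-type are algebraic}, Compos. Math. \textbf{160} (2024).
\bibitem{Mat} D.~Matsushita, \emph{On nef reductions of projective irreducible symplectic manifolds}, Math. Z. \textbf{258} (2008).
\bibitem{Mu1} S.~Mukai, \emph{Semi-homogeneous vector bundles on an abelian variety}, J. Math. Kyoto Univ. \textbf{18} (1978).
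\bibitem{Mu2} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. \textbf{81} (1981).
\bibitem{OAI} OpenAI, \emph{The strong hyperk\"ahler SYZ conjecture}, preprint, 2026, github.com/openai/math.
\bibitem{Ta} L.~Taelman, \emph{Derived equivalences of hyperk\"ahler varieties}, Geom. Topol. \textbf{27} (2023).
\bibitem{Ve} M.~Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. \textbf{162} (2013); erratum, \textbf{169} (2020).
\bibitem{Vo} C.~Voisin, \emph{Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes}, in Complex projective geometry, Cambridge University Press, 1992.
\bibitem{Za} Yu.~Zarhin, \emph{Hodge groups of K3 surfaces}, J. Reine Angew. Math. \textbf{341} (1983).
\end{thebibliography}

\end{document}
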